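\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{Entropy Power Inequalities Are Undecidable:\\ The Stam Region Has No Computable Description}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Stam region collects the entropy powers of all subset sums of $n$ independent random vectors, in all finite dimensions. Describing it means finding all entropy power inequalities for $n$ summands. We prove that for $n\geq 62$ this is impossible: no list of inequalities generated by an algorithm cuts out the closure of the region. Moreover, it is undecidable whether a given multiplicative entropy power inequality is true, and no algorithm approximates the best constant within a fixed factor. The proof rests on a dimension-free rigidity theorem for the Shannon--Stam inequality, which extracts from the Stam region a convex body of log-determinants. Using $\mathrm{MIP}^*=\mathrm{RE}$, we show that this body is not computable already for $31$ matrices.
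\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^d$ with density $f$. Its differential entropy is $h(X)=-\int f\log f$, with natural logarithms, and its entropy power is
\[
\N(X)=e^{2h(X)/d}.
\]
For independent $X_1,\ldots,X_n$ and nonempty $S\subset[n]=\{1,\ldots,n\}$, write $X_S=\sum_{i\in S}X_i$. Madiman and Ghassemi \cite{MG} defined $\Gamma_d(n)\subset\R^{2^n-1}$ as the set of vectors $(\N(X_S))_S$ arising from independent $\R^d$-valued summands with $h(X_{[n]})<+\infty$. They called
\[
\Gamma(n)=\bigcup_{d\geq1}\Gamma_d(n)
\]
the \emph{Stam region}. The dimension-free entropy power inequalities are exactly the constraints satisfied by this set.

Several families of constraints are known. They include the inequality of Shannon and Stam \cite{Sha,Sta}, its extensions to overlapping subsets \cite{ABBN,MB,MG}, the submodularity of the entropy of sums \cite{Mad}, and the Brascamp--Lieb type inequalities of \cite{AJN}. In \cite{MG} the closure $\overline{\Gamma(n)}$ was shown to be a logarithmically convex cone and was determined for $n=2$. The problem of describing it for larger $n$ was left open.

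The purpose of this paper is to show that the general problem has no solution. We use a generous notion of description.

\begin{defn}
A closed set $F\subset\R^k$ is \emph{effectively closed} if some algorithm lists open boxes with rational corners whose union is $\R^k\setminus F$.
\end{defn}

Suppose that $F$ is the solution set of a finite or infinite list of inequalities $g_j\geq0$, where an algorithm produces the list and can evaluate each continuous function $g_j$ to any precision. Then $F$ is effectively closed.

\begin{thm}\label{thm:region}
For every $n\geq62$, the set $\overline{\Gamma(n)}$ is not effectively closed.
\end{thm}

Because of logarithmic convexity, the natural inequalities to consider are multiplicative.

\begin{defn}
Let $c=(c_S)$ be an integer vector with $\sum_Sc_S=0$, and let $C>0$ be rational. The pair $(c,C)$ is \emph{valid} if
\begin{equation}\label{eq:epi}
\prod_S\N(X_S)^{c_S}\geq C
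\end{equation}
for all $d$ and all independent $\R^d$-valued $X_1,\ldots,X_n$ whose subset sums have finite entropies. The infimum of the left side is the \emph{best constant} $C(c)$.
\end{defn}

For example, the Shannon--Stam inequality is equivalent to the family $\N(X+Y)^{p+q}\geq\frac{(p+q)^{p+q}}{p^pq^q}\N(X)^p\N(Y)^q$, where $p,q$ are positive integers.

\begin{thm}\label{thm:undec}
Fix $n\geq62$.
\begin{enumerate}
\item[(i)] No algorithm lists exactly the valid pairs $(c,C)$. Hence validity is undecidable, and every sound proof system with mechanically checkable proofs fails to prove some valid inequality.
\item[(ii)] Let $B>1$. No algorithm returns a rational number in $[C(c)/B,\,B\,C(c)]$ for every input $c$ with $C(c)>0$.
\item[(iii)] There is no computable function $f$ such that every invalid pair $(c,C)$ has a counterexample in dimension at most $f(c,C)$.
\end{enumerate}
\end{thm}

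Both theorems come from an exact description of one part of the region. For independent $X,X'$, the Shannon--Stam inequality implies that the \emph{deficit}
\[
\delta(X,X')=\log\frac{\N(X+X')}{2\sqrt{\N(X)\N(X')}}
\]
is nonnegative. It is measured per dimension, so a small deficit does not force $X$ to be close to a Gaussian. The next theorem says that it does force the entropies of sums to behave as they do for Gaussians. For matrices $A_i$, put $A_S=\sum_{i\in S}A_i$.

\begin{thm}\label{thm:rigid}
For each $m$ there is an integer $K_m$ with the following property. Let $X_1,\ldots,X_m,X_1',\ldots,X_m'$ be independent random vectors in $\R^d$ whose subset sums have finite entropies. Put $Q=X_{[m]}$, $Q'=X'_{[m]}$, and
\begin{equation}\label{eq:deltapi}
\delta=\delta(Q,Q')+\sum_{i=1}^m\delta(X_i,X_i'),\qquad
\pi_S=\log\frac{\N(Q+X'_S)}{\N(Q)}.
\end{equation}
Then there are positive semidefinite real $d\times d$ matrices $A_1,\ldots,A_m$ with sum $I$ such that, for all nonempty $S\subset[m]$,
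\[
\Big|\pi_S-\frac1d\log\det(I+A_S)\Big|\leq K_m\big(\delta^{1/10}+\delta\big).
\]
\end{thm}

Let $\D_{m,d}$ be the compact set of vectors $\big(\frac1d\log\det(I+A_S)\big)_S$, where $A_1,\ldots,A_m$ are as in the theorem. Let $\D_m$ be the closure of $\bigcup_d\D_{m,d}$. Taking direct sums shows that $\D_m$ is convex. Allowing complex Hermitian matrices does not enlarge it, since they can be written as real symmetric matrices of twice the size.

Conversely, suppose that the $A_i$ are positive definite with sum $I$. Then
\begin{equation}\label{eq:gauss}
X_i,X_i'\sim N\big(0,A_i/(2\pi e)\big)\quad\Longrightarrow\quad
\delta=0,\quad \pi_S=\frac1d\log\det(I+A_S).
\end{equation}
Thus, in logarithmic coordinates, $\D_m$ is the closure of a linear image of the face $\{\delta=0\}$ of $\overline{\Gamma(2m)}$. Our last theorem concerns matrices only.

\begin{thm}\label{thm:det}
For every $m\geq31$, the convex body $\D_m$ is not effectively closed.
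\end{thm}

Its proof uses the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY}, which is the only deep result that we quote.

Section~\ref{sec:prelim} contains the analytic and algebraic tools, and Section~\ref{sec:proofs} proves the four theorems. Section~\ref{sec:question} asks whether determinant inequalities persist in von Neumann algebras. Section~\ref{sec:remarks} discusses earlier work and what remains open.

\section{Analytic and Algebraic Preliminaries}\label{sec:prelim}

Throughout, $\tr$ is the trace \emph{divided by the size of the matrix}. We put $\|A\|_1=\tr|A|$ and $\|A\|_2^2=\tr A^*A$.

\subsection{Fisher information and the deficit}

Write $H(X)=\log\N(X)=\frac2dh(X)$. Conditional entropy and mutual information are also multiplied by $2/d$, and are denoted by $H(\cdot\mid\cdot)$ and $\MI$. For a random vector $\xi$, put $\|\xi\|^2=\frac1d\E|\xi|^2$.

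Let $X^s=X+\sqrt sZ$, where $Z$ is a standard Gaussian vector, taken independently for each use unless stated otherwise. The score $\rho_U$ of $U$ is the gradient of its log-density, evaluated at $U$. The Fisher information matrix is $J(U)=\E\rho_U\rho_U^T$. For bounded $X$ we have $0\prec J(X^s)\preceq s^{-1}I$.

We use the following standard facts \cite{Sta,DCT,Zam,Mad}. In them $U,V,W$ are independent, and the quantities involved are assumed finite.
\begin{enumerate}
\item[(F1)] If $G_N$ is an independent Gaussian with covariance $N\succ0$, the gradient of $N\mapsto h(X+G_N)$ is $\frac12J(X+G_N)$. In particular, $\frac{d}{ds}H(X^s)=\tr J(X^s)$.
\item[(F2)] $\rho_{U+V}=\E[\rho_U\mid U+V]$. Consequently $J(U+V)\preceq J(U)$ and $J(U+V)^{-1}\succeq J(U)^{-1}+J(V)^{-1}$. Also $\E\Cov(U\mid U^u)=uI-u^2J(U^u)$.
\item[(F3)] $-\tr\log J(U)\leq H(U)-\log2\pi e\leq\tr\log\Cov(U)$.
\item[(F4)] $H(U+V+W)-H(U+V)\leq H(U+W)-H(U)$.
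\end{enumerate}

Define $\Phi_u(J)=(J^{-1}+uI)^{-1}$. By (F2), $J(X^{s+u})\preceq\Phi_u(J(X^s))$, with equality for Gaussians. The first lemma shows that a small deficit makes this almost an equality.

\begin{lem}\label{lem:twin}
Let $X,X'$ be independent, with bounded densities of compact support. Put $J_s=J(X^s)$, $J_s'=J(X'^s)$ and
\[
\varepsilon(s)=\tr\big[J_s+J_s'-4J(X^s+X'^s)\big].
\]
Then $\varepsilon\geq0$, $\delta(X^s,X'^s)\leq\delta(X,X')$, and $\int_0^\infty\varepsilon(s)\,ds\leq2\delta(X,X')$. Moreover, for $s>0$ and $T=2^ks$,
\begin{equation}\label{eq:twin}
\|J_s-J_s'\|_2^2\leq\frac{2\varepsilon(s)}s,\qquad
\tr\big[\Phi_{T-s}(J_s)-J_T\big]\leq6\sum_{j=0}^{k-1}\varepsilon(2^js).
\end{equation}
\end{lem}

\begin{proof}
Fix $s$. Write $X^s=X+\sqrt sZ$ and $X'^s=X'+\sqrt sZ'$, with scores $\rho,\rho'$, and abbreviate $J=J_s$, $\varepsilon=\varepsilon(s)$. By (F2),
\begin{equation}\label{eq:eps}
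\varepsilon=\big\|\rho+\rho'-\E[\rho+\rho'\mid X^s+X'^s]\big\|^2.
\end{equation}
By (F1), $\frac d{ds}\delta(X^s,X'^s)=-\varepsilon/2$. The deficit is nonnegative and continuous at $s=0$, so the first three assertions follow.

Conditionally on $X$, expand $\rho=\sum_{l\geq0}\rho_l(X;Z)$, where $\rho_l$ is a combination of Hermite polynomials of degree $l$ in $Z$. Expand $\rho'$ in the same way. Write $\rho_1=L(X)Z$ and $\rho_1'=L'(X')Z'$. The matrices $L,L'$ are independent, and
\[
\E L=\E\rho Z^T=-\sqrt sJ_s,\qquad \E L'=-\sqrt sJ_s'.
\]
With $W=(Z+Z')/\sqrt2$, we have $\E[\rho_l(X;Z)\mid X,X',W]=2^{-l/2}\rho_l(X;W)$, and likewise for $\rho_l'$. Conditioning on $(X,X',W)$ instead of $X^s+X'^s$ can only decrease \eqref{eq:eps}. Therefore
\begin{align*}
\varepsilon&\geq\sum_{l\geq1}\Big(\|\rho_l\|^2+\|\rho_l'\|^2-2^{-l}\|\rho_l(X;W)+\rho_l'(X';W)\|^2\Big)\\
&\geq\frac12\E\|L-L'\|_2^2+\frac12\sum_{l\geq2}\|\rho_l'\|^2.
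\end{align*}
Jensen's inequality now gives the first bound in \eqref{eq:twin}. It also shows that $R=\rho'-\rho_0'+\sqrt sJZ'$ satisfies
\[
\|R\|^2=\E\|L'-\E L\|_2^2+\sum_{l\geq2}\|\rho_l'\|^2\leq2\varepsilon.
\]

Put $Y=X^s+\sqrt sZ'$ and
\[
\xi=\rho-\sqrt sJZ'=(\rho+\rho')-\rho_0'-R.
\]
Since $X^s+X'^s=Y+X'$ and $\rho_0'$ is a function of $X'$, the vector $\xi$ is within $(1+\sqrt2)\sqrt\varepsilon$ of a function of $(Y,X')$. As $X'$ is independent of $(\xi,Y)$, we obtain $\|\xi-\E[\xi\mid Y]\|^2\leq6\varepsilon$.

The vector $Y$ has the law of $X^{2s}$, and $\rho_Y=\E[\rho\mid Y]=-\E[Z'\mid Y]/\sqrt s$. Hence $\E[\xi\mid Y]=(I+sJ)\rho_Y$. Since $\Cov(\xi)=J+sJ^2$,
\[
\E\Cov(\xi\mid Y)=(I+sJ)\big[\Phi_s(J)-J_{2s}\big](I+sJ).
\]
The bracket is positive semidefinite and $(I+sJ)^2\succeq I$. Thus $\tr[\Phi_s(J_s)-J_{2s}]\leq6\varepsilon(s)$.

Finally, $\Phi_{u+v}=\Phi_u\circ\Phi_v$. If $A\succeq A'\succ0$, then $\tr[\Phi_u(A)-\Phi_u(A')]\leq\tr[A-A']$, because $x-\Phi_u(x)$ is increasing. Telescoping over $s,2s,\ldots,2^ks$ proves the second bound in \eqref{eq:twin}.
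\end{proof}

In the next two lemmas, $U,V$ and the $W_j$ have the form $X^s$ with $X$ bounded. We fix $u>0$, and for any such vector $U$ we write
\begin{equation}\label{eq:CP}
\widehat U=U^u,\qquad C_U=\E\Cov(U\mid\widehat U),\qquad P_U=\big(J(U)+u^{-1}I\big)^{-1}.
\end{equation}

\begin{lem}\label{lem:coarse}
\emph{(a)} If $(V,\mathcal F)$ is independent of $(U,\widehat U)$, then
\[
0\leq\MI(U;\widehat U)-\MI(U+V;\widehat U\mid\mathcal F)\leq u^{-1}\tr\E\Cov(V\mid\mathcal F).
\]
\emph{(b)} If $U,V$ are independent, then $\MI(U+V;\widehat V)\leq2\delta(U,V)+u^{-1}\tr(C_U+C_V)$.
\end{lem}

\begin{proof}
By the chain rule, the difference in (a) equals $\MI(U;\widehat U\mid U+V,\mathcal F)$. The capacity bound for the Gaussian channel shows that this is at most $u^{-1}\tr\E\Cov(U\mid U+V,\mathcal F)$. Given $U+V$, the vectors $U$ and $V$ have the same conditional covariance, and (a) follows.

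Given $(\widehat U,\widehat V)$, the vectors $U,V$ remain independent, so their conditional deficit is nonnegative. Averaging gives
\[
\MI(U+V;\widehat U,\widehat V)\leq\delta(U,V)+\tfrac12\MI(U;\widehat U)+\tfrac12\MI(V;\widehat V).
\]
By (a), the left side is at least $\MI(U+V;\widehat V)+\MI(U;\widehat U)-u^{-1}\tr C_V$. Exchange $U$ and $V$ and add the two resulting inequalities. This proves (b).
\end{proof}

\begin{lem}\label{lem:sandwich}
We have $C_U-P_U=u^2[\Phi_u(J(U))-J(\widehat U)]\succeq0$. For independent $W_1,\ldots,W_k$,
\[
\tr\log\sum_jP_{W_j}\leq H\Big(\sum_jW_j\,\Big|\,\widehat W_1,\ldots,\widehat W_k\Big)-\log2\pi e\leq\tr\log\sum_jC_{W_j}.
\]
\end{lem}

\begin{proof}
The identity follows from (F2) and $P_U=uI-u^2\Phi_u(J(U))$.

The conditional score of $W_j$ given $\widehat W_j$ is $\eta_j=\rho_{W_j}+(\widehat W_j-W_j)/u$. It has mean zero and covariance $P_{W_j}^{-1}$. Put $P=\sum_jP_{W_j}$. By (F2), the conditional score of the sum is a conditional expectation of $P^{-1}\sum_jP_{W_j}\eta_j$, which has covariance $P^{-1}$. So the mean conditional Fisher information matrix of the sum is at most $P^{-1}$. Its mean conditional covariance is $\sum_jC_{W_j}$. Apply (F3) conditionally and use the concavity of $\tr\log$.
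\end{proof}

\subsection{The halting problem in fifteen operators}

A \emph{matrix ultraproduct} $\M$ consists of the norm-bounded sequences $(A_k)$, with $A_k\in M_{d_k}(\mathbb C)$, modulo those for which $\|A_k\|_2\to0$ along a fixed ultrafilter. It is a von Neumann algebra with the faithful trace $\tau=\lim\tr A_k$.

We use some standard properties. Elements $0\leq x\leq1$ are represented by matrices of the same kind, and so are finite families of projections with sum $1$. The algebra $M_L(\M)$ is again a matrix ultraproduct, as is $p\M p$ for a nonzero projection $p$.

Here is the form of $\mathrm{MIP}^*=\mathrm{RE}$ that we need \cite{JNVWY}; see \cite{GH} for this tracial formulation.

\medskip\noindent
\emph{There is an algorithm that maps a Turing machine $M$ to finite sets $\mathcal X,\mathcal A$, a rational probability distribution $\mu$ on $\mathcal X^2$, and a function $D:\mathcal X^2\times\mathcal A^2\to\{0,1\}$ such that
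\begin{equation}\label{eq:game}
\sup\sum_{x,y,\alpha,\beta}\mu(x,y)D(x,y,\alpha,\beta)\tr\big(E^x_\alpha E^y_\beta\big)
\end{equation}
equals $1$ if $M$ halts, and is at most $1/2$ otherwise. The supremum is over all $d$ and all projections $E^x_\alpha\in M_d(\mathbb C)$ with $\sum_\alpha E^x_\alpha=I$ for each $x$.}
\medskip

We first pass to a graph, as in \cite{MRV}.

\begin{lem}\label{lem:graph}
From $M$ one can compute a finite simple graph $G$ and an integer $q$ with the following property. The machine $M$ halts if and only if some matrix ultraproduct contains projections $E_i$, indexed by the vertices of $G$, such that
\begin{equation}\label{eq:packing}
E_iE_j=0\ \text{ for adjacent }i,j,\qquad\sum_i\tau(E_i)=q.
\end{equation}
\end{lem}

\begin{proof}
Say that $(x,\alpha)$ and $(y,\beta)$ conflict if $\mu(x,y)>0$ and $D(x,y,\alpha,\beta)=0$. The vertices of $G$ are the pairs $(x,\alpha)$ that do not conflict with themselves. Join two distinct vertices if they have the same $x$ or if they conflict in either order. Put $q=|\mathcal X|$.

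If $M$ halts, take the ultraproduct of a maximizing sequence in \eqref{eq:game}. Conflicting projections then have product zero, so \eqref{eq:packing} holds.

Conversely, assume \eqref{eq:packing}, and assign the zero projection to the deleted pairs. For each $x$ the projections $E_{(x,\alpha)}$ are orthogonal, so their traces add up to at most $1$. The total is $|\mathcal X|$, so they sum to $1$ for every $x$. Their matrix representatives show that \eqref{eq:game} equals $1$. Hence $M$ halts.
\end{proof}

The graph grows with $M$. The next proposition moves all of its complexity into coefficients.

Put $\varphi=\operatorname{Re}\tau$. For self-adjoint $y_1,\ldots,y_k$, define the \emph{symmetrized moment}
\[
\langle y_1,\ldots,y_k\rangle=\frac1{k!}\sum_{\sigma}\varphi(y_{\sigma(1)}\cdots y_{\sigma(k)}),
\]
where $\sigma$ runs over the permutations of $[k]$. On words in self-adjoint elements, $\varphi$ is invariant under rotation and reversal. So for $k\leq3$ this moment is just $\varphi(y_1\cdots y_k)$.

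Consider tuples $x_1,\ldots,x_{30}$ in matrix ultraproducts with $0\leq x_i\leq1$ and $x_{15+i}=1-x_i$ for $i\leq15$. Let $\mathcal S$ be the set of their moment vectors
\[
\big(\langle x_i:i\in T\rangle\big)_{T\subset[30],\ 1\leq|T|\leq4}.
\]
This is the closure of the corresponding set for matrices, so it is compact.

\begin{prop}\label{prop:fifteen}
From $M$ one can compute a finite system of affine equations with rational coefficients that has a solution in $\mathcal S$ if and only if $M$ halts.
\end{prop}

\begin{proof}
Take $G,q$ from Lemma~\ref{lem:graph}, and number the vertices $0,\ldots,N-1$. We may assume $N\geq1$, since otherwise $M$ does not halt.

\emph{Step 1: storing the graph in digits.} Put $L=N(N+1)$. For $0\leq k<L$, define bits $a_k,b_k$ as follows.
\begin{itemize}
\item $b_k=1$ if and only if $k<N$.
\item $a_k=1$ if and only if $k=i+jN$, where $1\leq j\leq i<N$ and $i$ is adjacent to $i-j$.
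\end{itemize}
Then $a_kb_k=0$. Extend both sequences with period $L$, and put
\[
z_k=\sum_{l\geq0}(a_{k+l}+2b_{k+l})4^{-l-1}.
\]
These numbers are rational, lie in $(0,1)$, and satisfy $z_{k+1}=4z_k-a_k-2b_k$. All digits are at most $2$, and the digit $2$ occupies exactly the first $N$ places of each period. Hence $z_0,\ldots,z_{L-1}$ are distinct.

\emph{Step 2: the relations.} Consider fifteen self-adjoint unknowns,
\[
-1\leq s_0,s_1,s_2,s_3,g\leq1,\qquad0\leq p,p',a,b,z,z',e,e',f,f'\leq1,
\]
subject to the following relations.
\begin{enumerate}
\item[(R1)] $s_i^2=1$ for each $i$; $p,a,b,e,f$ are projections; $ab=0$.
\item[(R2)] $a,b,e,f$ commute with $z$, and $s_0$ commutes with $p$.
\item[(R3)] $z'=s_1zs_1$,\ \ $s_0z's_0=4z-a-2b$,\ \ $p'=s_2ps_2$,\ \ $e'=s_0es_0=s_2es_2$,\ \ $f'=s_0fs_0=s_3fs_3$.
\item[(R4)] $g=\frac12(s_1s_2+s_2s_1)$ and $s_3=s_1s_0s_2$.
\item[(R5)] $\varphi(p)=1/L$,\ \ $\varphi(e)=q/N$, and
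\[
\varphi(p(z-z_0)^2)=\varphi(p'(z-z_N)^2)=\varphi(b(e-f)^2)=\varphi(aef)=0.
\]
\end{enumerate}
We claim that they are solvable in a matrix ultraproduct if and only if \eqref{eq:packing} is.

Suppose that \eqref{eq:packing} holds in $\M$, and put $E_N=0$. Work in $M_L(\M)$, with rows indexed by $k\in\mathbb Z/L\mathbb Z$. Let $s_0,s_1,s_2,s_3$ be the permutation matrices of the maps sending $k$ to $-k$, $1-k$, $N-k$ and $N+1-k$, respectively. Let $p,a,b,z,e,f$ be diagonal, with $k$-th entries
\[
\mathbf 1_{k=0},\quad a_k,\quad b_k,\quad z_k,\quad E_{k\bmod N},\quad E_{k\bmod(N+1)}.
\]
Define the remaining unknowns by (R3) and (R4).

The products $s_1s_0$, $s_2s_0$ and $s_3s_0$ are the shifts by $1$, $N$ and $N+1$. This gives (R1)--(R4). The entries of $e$ and $f$ agree for $k<N$. When $a_k=1$, with $k=i+jN$, they are $E_i$ and $E_{i-j}$, which are orthogonal. This gives (R5).

Conversely, suppose that (R1)--(R5) hold. Put $u=s_1s_0$ and $v=s_2s_0$. Since $s_1s_0s_2$ is self-adjoint, $uv=vu$. By (R3) and (R4),
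\[
u^{-1}zu=4z-a-2b,\qquad ve=ev,\qquad(uv)f=f(uv).
\]

Let $Q_k$ be the spectral projection of $z$ for the point $z_k$. It commutes with $a,b,e,f$. On its range, $u^{-1}zu$ acts as $4z_k-(a+2b)$. The operator $a+2b$ has spectrum in $\{0,1,2\}$. Only the value $a_k+2b_k$ is compatible with $0\leq u^{-1}zu\leq1$, because $0<z_{k+1}<1$. It follows that
\[
aQ_k=a_kQ_k,\qquad bQ_k=b_kQ_k,\qquad uQ_ku^{-1}\leq Q_{k+1}.
\]
By (R5), $p\leq Q_0$. Thus each of the $L$ orthogonal projections $Q_0,\ldots,Q_{L-1}$ has trace at least $1/L$. They therefore sum to $1$, and $Q_k=u^kpu^{-k}$.

Also $vpv^{-1}=p'\leq Q_N$, and equality holds because the traces agree. So the unitary $w=u^{-N}v$ commutes with both $u$ and $p$. Define projections in $p\M p$ by
\[
e_k=pu^{-k}eu^kp,\qquad f_k=pu^{-k}fu^kp.
\]
Since $e$ commutes with $u^Nw$ and $f$ commutes with $u^{N+1}w$,
\begin{equation}\label{eq:periodic}
e_{k+N}=we_kw^{-1},\qquad f_{k+N+1}=wf_kw^{-1}.
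\end{equation}

The equation $\varphi(b(e-f)^2)=0$ says that $e_k=f_k$ for $0\leq k<N$. The equation $\varphi(aef)=0$ says that the nonnegative numbers $\tau(e_kf_k)$ vanish whenever $a_k=1$. Such an index has the form $k=i+jN=(i-j)+j(N+1)$. By \eqref{eq:periodic},
\[
0=\tau(e_kf_k)=\tau(e_if_{i-j})=\tau(e_ie_{i-j}).
\]
Hence projections at adjacent vertices are orthogonal. Finally, $q/N=\tau(e)=(N+1)\sum_{i<N}\tau(e_i)$. The normalized trace of $p\M p$ is $L\tau$, so $e_0,\ldots,e_{N-1}$ satisfy \eqref{eq:packing} there. This proves the claim.

\emph{Step 3: the relations are affine in the moments.} Call a quantity \emph{accessible} if it is a rational affine combination of symmetrized moments of degree at most four, in each of which every unknown occurs at most twice. The quantities in (R5) are accessible. In view of the bounds on the unknowns, (R1) is equivalent to
\[
\varphi(1-s_i^2)=0,\qquad\varphi(x-x^2)=0\ \ (x=p,a,b,e,f),\qquad\varphi(ab)=0.
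\]

Assume (R1). Let $x$ be one of its involutions or projections, and let $y,y'$ be rational linear combinations of the other unknowns. Then
\[
\varphi(xyxy')=3\langle x,x,y,y'\rangle-2\varphi(x^2yy')
\]
is accessible, since $x^2$ can be replaced by $1$ or by $x$. Each relation in (R2) or (R3) says that one of the quantities
\begin{align*}
\|xy-yx\|_2^2&=2\varphi(x^2y^2)-2\varphi(xyxy),\\
\|xyx-y'\|_2^2&=\varphi(y^2)+\varphi(y'^2)-2\varphi(xyxy')\qquad(x^2=1)
\end{align*}
vanishes, and these are accessible. The first relation of (R4) says that
\[
\varphi(g^2)-2\varphi(gs_1s_2)+\tfrac12+\tfrac12\varphi(s_1s_2s_1s_2)=0.
\]
Once it holds, $\varphi(s_3s_1s_0s_2)=3\langle s_0,s_1,s_2,s_3\rangle-2\varphi(gs_0s_3)$ is accessible. The second relation of (R4) says that this number equals $1$.

Write the fifteen unknowns as $2x_i-1$ or $x_i$, according to their ranges. Replace a second occurrence of $x_i$ in any moment by $1-x_{15+i}$. Every accessible quantity then becomes a rational affine function on $\mathcal S$.
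\end{proof}

We also use a simple \emph{compactness principle}. Let $F$ be effectively closed. Let $\mathcal K$ be a subset of a closed rational box, defined by finitely many non-strict inequalities between computable continuous functions. Then a procedure, uniform in $\mathcal K$, stops exactly when $F\cap\mathcal K=\emptyset$. It lists boxes that miss $F$ and boxes that miss $\mathcal K$, and waits until finitely many of them cover the ambient box.

\section{Proofs}\label{sec:proofs}

We first deduce Theorems~\ref{thm:region} and~\ref{thm:undec} from Theorems~\ref{thm:rigid} and~\ref{thm:det}. For this purpose take $m=31$, and regard the first $62$ summands as $X_1,\ldots,X_{31},X_1',\ldots,X_{31}'$. The quantities $\delta$ and $\pi=(\pi_S)$ in \eqref{eq:deltapi} are affine functions of the vector $y=(\log\N(X_S))_{S\subset[n]}$. In Gaussian examples, any further summands have covariance $I/(2\pi e)$. Distances are measured in the supremum norm.

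\subsection{Proof of Theorem~\ref{thm:region}}

Suppose that $\overline{\Gamma(n)}$ is effectively closed. For a closed rational box $\mathcal B$ and an integer $j\geq1$, put
\[
\mathcal K(\mathcal B,j)=\Big\{\nu\in\big[\tfrac1{31j},n\big]^{2^n-1}:\ \delta(\log\nu)=0,\ \operatorname{dist}\big(\pi(\log\nu),\mathcal B\big)\leq\tfrac1j\Big\}.
\]
By Theorem~\ref{thm:rigid} and continuity, every $\nu\in\overline{\Gamma(n)}$ with positive coordinates and $\delta(\log\nu)=0$ has $\pi(\log\nu)\in\D_{31}$. So if $\mathcal B$ misses $\D_{31}$, then $\mathcal K(\mathcal B,j)$ misses $\overline{\Gamma(n)}$ for all large $j$.

Suppose instead that $\mathcal B$ contains a point of $\D_{31}$. Take matrix tuples whose log-determinant vectors converge to that point, and replace each $A_i$ by $(1-\frac1j)A_i+\frac1{31j}I$. This moves each coordinate by at most $1/j$. The Gaussians in \eqref{eq:gauss} then have all their entropy powers in $[\frac1{31j},n]$. A subsequential limit belongs to $\mathcal K(\mathcal B,j)\cap\overline{\Gamma(n)}$, and this holds for every $j$.

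By the compactness principle, we can therefore list the closed rational boxes that miss $\D_{31}$. Their interiors cover its complement, which contradicts Theorem~\ref{thm:det}.

\subsection{Proof of Theorem~\ref{thm:undec}}

For a nonzero integer vector $\phi$, let $\mu_d(\phi)$ and $\mu(\phi)$ be the minima of $x\mapsto\phi\cdot x$ over $\D_{31,d}$ and $\D_{31}$. We first show that the following is impossible.
\begin{itemize}
\item[$(*)$] An algorithm lists pairs $(\phi,\theta)$ with $\theta$ rational and $\theta\leq\mu(\phi)$. For some fixed $B_0$, every $\phi$ occurs with some $\theta\geq\mu(\phi)-B_0$.
\end{itemize}
Indeed, $\D_{31}$ is compact and convex. Any point $x$ outside it satisfies $\phi\cdot x<\mu(\phi)-B_0$ for some integer vector $\phi$, by separation and scaling. Under $(*)$, the listed half-spaces $\{\phi\cdot x\geq\theta\}$ would cut out $\D_{31}$, contrary to Theorem~\ref{thm:det}.

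Given $\phi$, put $a=K_{31}\sum_S|\phi_S|$ and $\lambda=2a^{10}$. Since $\lambda$ is even,
\[
\phi\cdot\pi(y)+\lambda\delta(y)=c\cdot y-32\lambda\log2,
\]
where $c=c(\phi)$ is a computable integer vector with sum zero. We have $a\delta^{1/10}\leq1+a^{10}\delta$. Theorem~\ref{thm:rigid} therefore gives, for summands in $\R^d$,
\begin{equation}\label{eq:lower}
\phi\cdot\pi(y)+\lambda\delta(y)\geq\mu_d(\phi)-1.
\end{equation}
Together with the Gaussian examples \eqref{eq:gauss}, this yields
\begin{equation}\label{eq:constant}
\mu(\phi)-1\leq\log C(c(\phi))-32\lambda\log2\leq\mu(\phi).
\end{equation}

A list of the valid pairs would give lower bounds converging to $C(c(\phi))$. By \eqref{eq:constant}, this would give $(*)$, which proves (i). The constants $C(c(\phi))$ are positive, so an algorithm as in (ii) would also give $(*)$.

For (iii), suppose that $f$ exists. Each $\mu_d(\phi)$ can be computed to any precision, by minimizing a Lipschitz function over finite nets of matrix tuples. For each integer $k$, put $C=2^{32\lambda+k}$, and try to certify that
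\[
\mu_d(\phi)>k\log2+1\quad\text{for all }d\leq f(c(\phi),C).
\]
If this succeeds, then \eqref{eq:lower} rules out counterexamples to $(c(\phi),C)$ in those dimensions. The pair is then valid, so $\mu(\phi)\geq k\log2$. The search succeeds whenever $k\log2<\mu(\phi)-1$. This gives $(*)$ once more.

\subsection{Proof of Theorem~\ref{thm:rigid}}

All implied constants depend only on $m$. The idea is to show that the increments $\pi_S$ are hardly affected by very fine or very coarse scales. On the remaining scales, Lemmas~\ref{lem:twin} and~\ref{lem:sandwich} apply.

\emph{Step 1: reductions.} Condition each summand on the event that its norm and its density value are both at most $R$. If a subset sum has density $f$, its new density is $g_R/p_R$, where $g_R\uparrow f$ and $p_R\to1$. Since $|g_R\log g_R|\leq f|\log f|+f/e$, all entropies converge as $R\to\infty$. The set $\D_{m,d}$ is compact. We may thus assume that all summands have bounded densities of compact support.

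Entropy increases when an independent summand is added. Hence
\[
0\leq\pi_S\leq H(Q+Q')-H(Q)\leq2\delta+2\log2,
\]
which settles the case $\delta>m^{-10}$. It remains to obtain the error $O(t)$ whenever $0<t\leq1/m$ and $\delta\leq t^{10}$.

Consider $H(Q+G_N)-\frac12\tr\log N$ as a function of $N\succ0$. The density of $Q$ is at most a constant multiple of the standard Gaussian density. So this function is at least $\tr\log(I+N)-\frac12\tr\log N$ minus a constant, and it has a minimizer. By (F1), $J(Q+G_N)=\frac12N^{-1}$ at the minimizer. Apply $N^{-1/2}$ to all summands, which changes neither $\delta$ nor $\pi$. We now have
\begin{equation}\label{eq:norm}
J(Q^1)=\tfrac12I.
\end{equation}

\emph{Step 2: the matrices.} Let $\varepsilon$ be the sum of the functions in Lemma~\ref{lem:twin} for the $m+1$ pairs $(X_i,X_i')$ and $(Q,Q')$. Then
\[
\int_{t/2}^t\sum_{j\geq0}\varepsilon(2^js)\,ds\leq\int_0^\infty\varepsilon(s)\,ds\leq2t^{10}.
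\]
Choose $s\in[t/2,t]$ with $\sum_j\varepsilon(2^js)\leq4t^9$. Choose $T=2^ks\in[2t^{-2},4t^{-2}]$, and put $u=T-s$, so that $t^{-2}\leq u\leq4t^{-2}$. We use the notation \eqref{eq:CP} with this $u$. Set
\[
B=Q+\sqrt sZ,\qquad U_i=X_i+\sqrt sZ,\qquad V_i=X_i'+\sqrt sZ_i,
\]
where $Z,Z_1,\ldots,Z_m$ are independent standard Gaussians. Define the positive semidefinite matrices
\[
M_i=J(U_i)^{-1}-sI,\qquad M=J(B)^{-1}-sI.
\]
The law of $Q^1$ is obtained by adding a Gaussian of covariance $(1-ms)I$ to independent copies of $U_1,\ldots,U_m$. It is also obtained by adding one of covariance $(1-s)I$ to $B$. By (F2) and \eqref{eq:norm},
\begin{equation}\label{eq:Mbounds}
\sum_iM_i\preceq I,\qquad M\preceq I,\qquad J(Q^T)\preceq(1+T)^{-1}I.
\end{equation}

For each $W\in\{B,U_i,V_i\}$, Lemmas~\ref{lem:twin} and~\ref{lem:sandwich} give
\[
\|C_W-P_W\|_1\leq24t^9u^2=O(t^5),\qquad C_W\succeq P_W\succeq\tfrac t4I.
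\]
For $W=B$ or $U_i$ we have $J(W)^{-1}\preceq2I$. In these cases $P_W$ differs from $J(W)^{-1}$ by at most $4/u\leq4t^2$ in operator norm. Lemma~\ref{lem:twin} also gives $\|J(U_i)-J(V_i)\|_2\leq4t^4$. Since $P_{V_i}\preceq uI$ and $P_{U_i}\preceq2I$,
\[
\|P_{V_i}-P_{U_i}\|_2=\big\|P_{V_i}\big(J(U_i)-J(V_i)\big)P_{U_i}\big\|_2\leq8ut^4=O(t^2).
\]
Finally, the last bound in \eqref{eq:Mbounds} gives
\[
C_B\succeq\Big(u-\frac{u^2}{1+T}\Big)I\succeq(1+s-4t^2)I.
\]
As $M\preceq I$ and $\|C_B-M-sI\|_1=O(t^2)$, it follows that $\tr(I-M)=O(t^2)$.

To summarize, with errors $O(t^2)$ in the norm $\|\cdot\|_1$,
\begin{equation}\label{eq:approx}
C_B,\ P_B\approx(1+s)I,\qquad C_{U_i},\ C_{V_i},\ P_{V_i}\approx M_i+sI.
\end{equation}
The inequality $1/x\leq1+(1+s-x)/s$ on $[s,1+s]$ also shows that
\begin{equation}\label{eq:JB}
\tr J(B)\leq1+s^{-1}\tr(I-M)=O(1).
\end{equation}

\emph{Step 3: fine scales.} Put $\Theta(Y)=H(Y^s)-H(Y)$. By (F4), $\Theta$ decreases when an independent summand is added. Therefore
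\begin{align*}
0\leq\Theta(Q)-\Theta(Q+X'_S)&\leq\Theta(Q)+\Theta(Q')-2\Theta(Q+Q')\\
&=2\big[\delta(Q,Q')-\delta(Q^s,Q'^s)\big]+2\big[H((Q+Q')^{2s})-H((Q+Q')^s)\big]\\
&\leq2\delta+2s\tr J(B).
\end{align*}
The last step uses (F1) and (F2). For the same reason, $V_S=\sum_{i\in S}V_i$ satisfies
\[
0\leq H(B+V_S)-H(B+X'_S)\leq ms\tr J(B).
\]
By \eqref{eq:JB},
\begin{equation}\label{eq:fine}
\pi_S=H(B+V_S)-H(B)+O(t).
\end{equation}

\emph{Step 4: coarse scales.} Let $\mathcal F=(\widehat V_i)_{i\in S}$. Expand $\MI(\mathcal F;B+V_S)$ by the chain rule, and in the $i$-th term reveal all $V_j$ with $j\neq i$. Since $B$ is the sum of $U_i$ and an independent vector, data processing gives
\[
\MI(\mathcal F;B+V_S)\leq\sum_{i\in S}\MI(\widehat V_i;B+V_i)\leq\sum_{i\in S}\MI(\widehat V_i;U_i+V_i).
\]
We have $\delta(U_i,V_i)\leq\delta$ by Lemma~\ref{lem:twin}. So the last sum is $O(t^2)$, by Lemma~\ref{lem:coarse}(b) and \eqref{eq:approx}. Lemma~\ref{lem:coarse}(a) gives
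\[
\MI(B+V_S;\widehat B\mid\mathcal F)=\MI(B;\widehat B)+O(t^2).
\]
Combining these estimates with \eqref{eq:fine}, we obtain
\begin{equation}\label{eq:coarse}
\pi_S=H(B+V_S\mid\widehat B,\mathcal F)-H(B\mid\widehat B)+O(t).
\end{equation}

\emph{Step 5: conclusion.} Apply Lemma~\ref{lem:sandwich} to both entropies in \eqref{eq:coarse}. On matrices that are at least $\frac t4I$, the function $\tr\log$ is Lipschitz for $\|\cdot\|_1$ with constant $4/t$. So \eqref{eq:approx} yields
\begin{align*}
\pi_S&=\tr\log\big((1+s+|S|s)I+M_S\big)-\log(1+s)+O(t)\\
&=\tr\log(I+M_S)+O(t).
\end{align*}

It remains to make the matrices sum to $I$. By \eqref{eq:Mbounds}, we have shown in particular that $H(Q+Q')-H(Q)\leq\log2+O(t)$. The hypotheses are symmetric in the two families, so the same bound holds for $H(Q+Q')-H(Q')$. The two differences add up to at least $2\log2$. Hence $\tr\log(I+M_{[m]})\geq\log2-O(t)$.

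Since $\log2-\log(1+x)\geq(1-x)/2$ on $[0,1]$, we get $\tr(I-M_{[m]})=O(t)$. Take $A_1=M_1+I-M_{[m]}$, and $A_i=M_i$ for $i>1$. This changes each log-determinant by $O(t)$ and completes the proof.

\subsection{Proof of Theorem~\ref{thm:det}}

Merging matrices exhibits $\D_{31}$ as a coordinate projection of $\D_m$ for $m>31$. By the compactness principle, it suffices to treat $m=31$.

For $0<\eta\leq1/16$, let $\D^\eta$ be the set of $y\in\D_{31}$ satisfying
\begin{equation}\label{eq:slice}
y_{\{i,15+i\}}=\log(1+\eta)\quad(1\leq i\leq15),\qquad y_{\{31\}}=\log(2-15\eta).
\end{equation}
Any $y\in\D_{31}$ has the form $y_S=\tau\log(1+a_S)$, where the $a_i$ are positive elements of a matrix ultraproduct with sum $1$. If \eqref{eq:slice} holds, Jensen's inequality gives
\[
\tau(a_i+a_{15+i})\geq\eta,\qquad\tau(a_{31})\geq1-15\eta.
\]
The right sides add up to $1$, so all these inequalities are equalities. Strict concavity of the logarithm then forces $a_i+a_{15+i}=\eta1$. Thus $x_i=a_i/\eta$, for $i\leq30$, is a tuple of the kind that defines $\mathcal S$. Conversely, every such tuple gives a point of $\D^\eta$, on setting $a_i=\eta x_i$ and $a_{31}=(1-15\eta)1$.

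For $T\subset[30]$ with $k=|T|\in\{1,2,3,4\}$, put
\[
(\Lambda_\eta y)_T=\frac{(-1)^{k-1}}{(k-1)!\,\eta^k}\sum_{\emptyset\neq S\subset T}(-1)^{k-|S|}y_S.
\]
Expand $y_S=\tau\log(1+\eta x_S)$ in a power series. The alternating sum retains exactly the words that use every letter of $T$. The words of length $k$ contribute $\langle x_i:i\in T\rangle$ to $(\Lambda_\eta y)_T$. The longer words contribute at most
\[
\frac1{(k-1)!\,\eta^k}\sum_{l>k}\frac{(k\eta)^l}l\leq50\eta
\]
in absolute value. Hence $\Lambda_\eta(\D^\eta)$ and $\mathcal S$ are within Hausdorff distance $50\eta$ in the supremum norm.

Given a machine $M$, compute the equations of Proposition~\ref{prop:fifteen}. Scale them so that their linear parts have $\ell^1$ norm at most $1$. Let $r_M$ be the largest absolute value of their residuals, which is a $1$-Lipschitz function. Define
\[
\mathcal K(M,\eta)=\big\{y\in[0,1]^{2^{31}-1}:\ \eqref{eq:slice}\text{ holds and }r_M(\Lambda_\eta y)\leq50\eta\big\}.
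\]
If $M$ halts, then $r_M$ vanishes somewhere on $\mathcal S$. So $\mathcal K(M,\eta)$ meets $\D_{31}$ for every $\eta$. If $M$ does not halt, then $r_M$ has a positive minimum on the compact set $\mathcal S$. So $\mathcal K(M,\eta)$ misses $\D_{31}$ once $100\eta$ is smaller than that minimum.

If $\D_{31}$ were effectively closed, we could apply the compactness principle to $\eta=1/16,1/17,\ldots$ in parallel. The resulting procedure would stop exactly when $M$ does not halt. Running it alongside $M$ would decide the halting problem, which is impossible.

\section{Discussion of a question}\label{sec:question}

Many determinant inequalities are proved by concavity, Schur complements or sums of squares. Such arguments also work in a von Neumann algebra with a faithful normal tracial state $\tau$, when $\frac1d\log\det$ is replaced by $\tau\log$. One may ask whether this is always so.

\begin{question}\label{q:vn}
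Suppose that a linear inequality holds on $\D_m$. Does it hold for $(\tau\log(1+a_S))_S$, whenever $a_1,\ldots,a_m$ are positive elements with sum $1$ in such an algebra?
\end{question}

\begin{prop}
For $m\geq31$, the answer to Question~\ref{q:vn} is negative.
\end{prop}

\begin{proof}
Let $\D_m^*$ be the set of all these vectors, so that $\D_m\subset\D_m^*$. By the GNS construction, the moment functionals of the tuples in question are exactly the linear functionals $\ell$ on noncommutative polynomials such that
\[
\ell(1)=1,\quad\ell(PR)=\ell(RP),\quad\ell(P^*P)\geq0,\quad\ell(P^*a_iP)\geq0,\quad\ell\big((1-a_{[m]})P\big)=0
\]
for all polynomials $P,R$. Their values on words lie in the unit disc. It suffices to impose the conditions for coefficients in $\mathbb Q+\sqrt{-1}\,\mathbb Q$. They then form a computable list of closed conditions on a product of discs, each involving finitely many coordinates.

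On $[0,1]$, the function $\log(1+x)$ is a computable uniform limit of polynomials. By compactness, $\D_m^*$ is closed. Moreover, a closed rational box misses it exactly when finitely many of the conditions, together with one polynomial approximation, already certify this. So $\D_m^*$ is effectively closed. By Theorem~\ref{thm:det} it contains a point outside $\D_m$, and a separating hyperplane gives the required inequality.
\end{proof}

This is a determinantal form of the failure of Connes' embedding property, which was established in \cite{JNVWY}. Scale $\phi$ in the separating inequality and apply \eqref{eq:constant}. The result is a valid entropy power inequality whose Gaussian case is false in some tracial von Neumann algebra. No argument that works for all such algebras can prove it.

\section{Remarks}\label{sec:remarks}

\begin{enumerate}
\item Madiman and Ghassemi \cite{MG} compared the Stam region with the region of joint entropies of dependent discrete variables. There, submodularity is known to be insufficient \cite{ZY}, and infinitely many inequalities are needed \cite{Mat}. Undecidability has been proved for conditional information inequalities \cite{Li,KY} and for membership in the closed entropic cone \cite{Yas}. Those results concern exact constraints on joint entropies. Theorem~\ref{thm:undec} concerns a single unconditional inequality for sums, with a fixed number of summands, and it also excludes approximation.

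\item The uncomputability of trace optimization over matrices of all sizes comes from \cite{JNVWY}, and was developed for general polynomials in \cite{GH}. In the underlying games, the number of operators grows with the machine. Undecidability of exact membership for quantum correlations of constant size was proved in \cite{FMS}. Proposition~\ref{prop:fifteen} fixes both the number of operators and the degree of the moments, for sets closed under matrix limits. Its device of storing a tape in the digits of a number is classical in the theory of computation by dynamical systems \cite{Moo}.

\item Stability results for the entropy power inequality usually bound a distance from the Gaussian family; see \cite{CS,CFP,EM,EGK}. Theorem~\ref{thm:rigid} has a different form for a reason. In a fraction $\eta$ of the coordinates, take a wide discrete Gaussian plus very small noise, and in the others take a standard Gaussian. Two independent copies have deficit about $\eta\log2$. Yet their relative entropy per coordinate from every Gaussian can be arbitrarily large.

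\item Several ideas in the proof of Theorem~\ref{thm:rigid} have earlier sources. Hermite expansions of scores go back to Brown and were used by Barron \cite{Bar}. Studying the deficit along Gaussian observations is the approach of Eldan and Mikulincer \cite{EM}. The chain rule in Lemma~\ref{lem:coarse} is similar to the fibring argument of Gowers, Green, Manners and Tao \cite{GGMT}.

\item The lower bound \eqref{eq:lower} holds for all distributions, while the upper bound in \eqref{eq:constant} uses only Gaussians. Theorem~\ref{thm:undec} therefore remains true if the summands are restricted to any class containing the nondegenerate Gaussians. This includes log-concave vectors. It also includes the Gaussians themselves, for which \eqref{eq:epi} is a determinant inequality.

\item We have not optimized the number $62$ or the exponent $1/10$. The proof says nothing about $3\leq n\leq61$, and an explicit description of $\overline{\Gamma(3)}$ may well exist. It also needs unbounded dimension, so the computability of $\overline{\Gamma_d(n)}$ for fixed $d$ is not settled here.
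\end{enumerate}

\end{document}
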